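\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}
\title{Asymptotic structure of large steady Navier--Stokes flow\\
around a rotating obstacle in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study steady Navier--Stokes flow around a rotating obstacle in three
dimensions, with no assumption of smallness or symmetry.
Every Leray solution is axisymmetric at infinity up to an explicit dipole.
For every obstacle and every nonzero angular velocity there is a solution
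which decays at an algebraic rate in all directions and belongs to $L^q$ for
some $q<6$.
\end{abstract}

\section{Introduction}\label{intro}

Consider a viscous incompressible fluid filling an exterior domain
$\Omega\subset\R^3$ with smooth boundary. The obstacle $\R^3\setminus\Omega$
turns about the $x_3$-axis with constant angular velocity $a\neq0$.
Write $x^\perp=e_3\times x$. A flow which is steady as seen from the obstacle
obeys
\begin{equation}
-\Delta u-a\,(x^\perp\cdot\nabla u-u^\perp)+u\cdot\nabla u+\nabla p=f,
\qquad \dv u=0\qquad\text{in }\Omega,
\label{ns}
\end{equation}
\begin{equation}
u|_{\partial\Omega}=ax^\perp,\qquad u\to0\quad\text{as }|x|\to\infty.
\label{bc}
\end{equation}
For data of any size, the method of Leray \cite{L} yields a solution with
\begin{equation}
\nabla u\in L^2(\Omega),\qquad u\in L^6(\Omega),
\label{leray}
\end{equation}
see Silvestre \cite{Si} and Galdi \cite[Chapter XI]{Ga-b}.
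The question, which goes back to Finn \cite{F}, is how such a flow behaves at
large distance.

Every steady rigid motion is a screw motion. When the velocity along its axis
is not zero, the question has been answered for large data by Babenko
\cite{Ba} (translation) and by Galdi and Kyed \cite{GK1} (translation with
rotation). Pure rotation is the remaining case, and there the theory is
restricted to small data. Galdi \cite{Ga03} constructed a small solution which
decays like $|x|^{-1}$. Farwig and Hishida \cite{FH} showed that its leading
term is a Landau solution, see also \cite{FGK} and \cite{GK2}.
For large data and a general obstacle, as far as I know, no pointwise rate of
decay and no summability below the exponent $6$ has been obtained for any
solution. The same difficulty for $a=0$ is well known, see \cite{CPZ}.

We prove the following for an arbitrary obstacle and arbitrary $a\neq0$.
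(i) Every solution of class \eqref{leray} differs from an axisymmetric field
by a dipole of order $|x|^{-3}$ and a smaller remainder. The dipole is
determined by the force perpendicular to the axis (Theorem \ref{structure}).
(ii) There is a solution with
\[
u(x)=O(|x|^{-2/5}\log|x|),\qquad u\in L^{q_0}(\Omega),
\]
where $q_0<6$ is an absolute constant (Theorems \ref{decay} and
\ref{existence}).
This falls short of the expected rate $|x|^{-1}$, and of the exponent
$q=9/2$ familiar from the problem of the energy equality. Neither that rate
nor the energy equality is proved here.

Our starting point is the paper \cite{H} of Hishida. He found that, in the
plane, the oscillation caused by rotation improves the decay of the
fundamental solution enough to remove the Stokes paradox. Small nonlinear
plane flows were then treated by Higaki, Maekawa and Nakahara \cite{HMN} and
by Hishida and Kyed \cite{HK}. In three dimensions the oscillation does not
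affect the axisymmetric part of the flow. On the complementary part, however,
it makes the gradient of the fundamental solution act as an integrable kernel.
The mere convergence $u\to0$ then takes the place of smallness.
The corresponding kernel estimates for time-periodic flow are due to Kyed
\cite{K}. For their use when the mean translation is not zero, see
Eiter \cite{E}.

After this reduction we can use the scalar equations of axisymmetric flow.
For exactly axisymmetric solutions, decay with respect to the distance from
the axis was proved by Choe and Jin \cite{CJ}, Weng \cite{W} and Carrillo, Pan
and Zhang \cite{CPZ}; see also \cite{KTW} and \cite{WY}.
Weng \cite{W} obtained a rate along the axis for flow without swirl.
The preprint \cite{WX} announces the rate $|x|^{-1}$ for such flow in the
whole space, together with a dichotomy for the swirl; we make no use of it.
In our problem the mean swirl is present, and the part of the flow which is
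not axisymmetric acts on it as a source.
We control this source by a weighted estimate which is uniform along a damped
approximation of the kind used in \cite{H}.
To get below $L^6$ we estimate the total head pressure along streamlines.
This is a quantitative form of the combination of the Bernoulli law with the
maximum principle in Amick \cite{A} and Korobkov, Pileckas and Russo
\cite{KPR1}. We return to the velocity by a weighted identity in the spirit of
\cite{FR} and \cite{KPR2}.

The results are stated in section \ref{result}.
Section \ref{funda} contains the estimates which come from the fundamental
solution. The three theorems are proved in sections \ref{proof-1},
\ref{proof-2} and \ref{proof-3}.

\section{Results}\label{result}

Let $(r,\theta,z)$ be cylindrical coordinates with frame $e_r,e_\theta,e_3$,
so that $x^\perp=re_\theta$. We set
\[
\jp{x}=1+|x|,\qquad B_\rho=\{|x|<\rho\},\qquad A_\rho=\{\rho\le|x|<2\rho\}.
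\]
Throughout, $f\in C^\infty(\overline\Omega)$ has bounded support.
We fix $R\ge2$ such that $B_R$ contains the obstacle and the support of $f$,
and put $E=\{|x|>R\}$. The stress tensor is $T(u,p)=Du-p\mathbb I$ with
$Du=\nabla u+(\nabla u)^T$, and $\nu$ is the unit normal on $\partial\Omega$
pointing out of $\Omega$.

By a \emph{Leray solution} we mean a solution
$\{u,p\}\in C^\infty(\overline\Omega)$ of \eqref{ns}--\eqref{bc} of class
\eqref{leray}. No energy inequality is required.
We always extend $u$ by $ax^\perp$ and $p$ by zero into the obstacle.

Let $O(t)$ be the rotation about $e_3$ through the angle $t$.
For scalar, vector and tensor fields we define, respectively,
\[
S_tp=p(O(t)\,\cdot),\qquad S_tu=O(t)^Tu(O(t)\,\cdot),\qquad
S_tF=O(t)^TF(O(t)\,\cdot)O(t).
\]
A bar denotes the mean over $t\in(0,2\pi)$. Thus
\[
\overline u=\frac1{2\pi}\int_0^{2\pi}S_tu\,dt
\]
is the axisymmetric field obtained by averaging the cylindrical components of
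$u$ in $\theta$. With $\mathcal Au=x^\perp\cdot\nabla u-u^\perp$ we have
$\frac d{dt}S_tu=S_t\mathcal Au$, and hence $\overline{\mathcal Au}=0$.
The velocity in the inertial frame is $S_{-at}u$.

\begin{theorem}\label{structure}
Let $a\neq0$. Every Leray solution satisfies
\begin{equation}
u(x)=\overline u(x)+\frac1{4\pi a}\,\nabla\frac{N^\perp\cdot x}{|x|^3}
+o(|x|^{-3})\qquad\text{as }|x|\to\infty,
\label{dipole}
\end{equation}
where
\[
N=\int_{\partial\Omega}T(u,p)\nu\,d\sigma+\int_\Omega f\,dy
-a^2\int_{\R^3\setminus\Omega}y\,dy .
\]
Moreover,
\begin{equation}
|u(x)|+|\overline u(x)|\le C\Big(\frac{\log(2+r)}{1+r}\Big)^{1/2}.
\label{off-axis}
\end{equation}
\end{theorem}

Estimate \eqref{off-axis} gives no decay along the axis.
For that we impose a condition on the mean angular momentum
\[
\Gamma=x^\perp\cdot\overline u=r\,\overline u_\theta .
\]

\begin{theorem}\label{decay}
Let $a\neq0$ and let $\{u,p\}$ be a Leray solution such that
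\begin{equation}
\Gamma(x)\to0\qquad\text{as }|x|\to\infty.
\label{no-swirl}
\end{equation}
\begin{enumerate}
\item \emph{(pointwise decay)} As $|x|\to\infty$,
\begin{equation}
u=O\Big(\frac{\log|x|}{|x|^{2/5}}\Big),\qquad
\curl u=O\Big(\frac{(\log|x|)^2}{|x|}\Big),\qquad
\Gamma=O\Big(\frac{\log|x|}{|x|}\Big).
\label{rates}
\end{equation}
\item \emph{(summability)} We have $u\in L^{q_0}(\Omega)$, where $q_0<6$ is
an absolute constant.
\end{enumerate}
\end{theorem}

Condition \eqref{no-swirl} can always be met.

\begin{theorem}\label{existence}
For every $\Omega$, every $f$ as above and every $a\neq0$ there is a Leray
solution which satisfies \eqref{no-swirl} and the energy inequality
\begin{equation}
\frac12\int_\Omega|Du|^2dx\le
a\int_{\partial\Omega}x^\perp\cdot T(u,p)\nu\,d\sigma+\int_\Omega f\cdot u\,dx.
\label{energy}
\end{equation}
This solution has all the properties stated in Theorems \ref{structure} and
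\ref{decay}.
\end{theorem}

I do not know whether \eqref{no-swirl} holds for every Leray solution.
The constants in the estimates depend on $a$, and nothing is claimed about the
limit $a\to0$.

\section{Fundamental solution}\label{funda}

With a view to Theorem \ref{existence}, we consider in this section smooth
solutions of
\begin{equation}
\varepsilon u-\Delta u-a\mathcal Au+u\cdot\nabla u+\nabla p=f,\quad
\dv u=0\quad\text{in }\Omega,\qquad u|_{\partial\Omega}=ax^\perp,
\label{damped}
\end{equation}
where $0\le\varepsilon\le1$ and
$\|\nabla u\|_{L^2}+\|u\|_{L^6}\le\Lambda$.
The constants of this section depend on $\Omega$, $a$, $f$ and $\Lambda$, but
not on $\varepsilon$. We first record two preliminary facts.

\begin{lemma}\label{regular}
For every $k\ge0$ we have $|\nabla^ku|\le C_k$ in $\Omega$, and
$\nabla^ku(x)\to0$ as $|x|\to\infty$.
If $p$ has mean zero over $\Omega\cap B_R$, then $|T(u,p)|\le C$ on
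$\partial\Omega$.
\end{lemma}

\begin{proof}
On bounded sets the estimates follow by bootstrapping from the regularity
theory of the Stokes system \cite[Chapter IV]{Ga-b}.
In $E\times\R$ the field $w=S_{-at}u$ solves the nonstationary Navier--Stokes
system with the additional term $\varepsilon w$. Hence
\[
(\partial_t+\varepsilon-\Delta)\curl w=\curl(w\times\curl w),\qquad
-\Delta w=\curl\curl w .
\]
The norms of $w$ in $L^\infty_tL^6_x$ and of $\curl w$ in $L^\infty_tL^2_x$
are at most $C\Lambda$. The interior argument of Serrin \cite{Se} uses only
these two equations. It bounds all spatial derivatives of $w$ on unit
parabolic cylinders in terms of $\Lambda$.
Since $u\in L^6$, these bounds also give the convergence to zero.
\end{proof}

The next lemma is of Brezis--Gallouet type. For its first part, compare
\cite{CPZ}.

\begin{lemma}\label{log}
Let $w$ be an axisymmetric Lipschitz function.
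\begin{enumerate}
\item If $w$ is defined on $\R^3$, then
\[
|w(x)|\le C\big(\|\nabla w\|_{L^2}+\|w\|_{L^6}+\|w\|_{W^{1,\infty}}\big)
\Big(\frac{\log(2+r)}{1+r}\Big)^{1/2}.
\]
\item If $w$ is defined on $A_\rho$, $\rho\ge2$, then
\[
\int_\rho^{2\rho}\max_{|x|=s}w^2\,ds\le
C\log\rho\int_{A_\rho}\Big(|\nabla w|^2+\frac{w^2}{\rho^2}\Big)dx
+C\rho^{-9}\|\nabla w\|_{L^\infty(A_\rho)}^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
1. Let $r\ge4$. Consider the disk of radius $r/2$ about $(r,z)$ in the
meridian half-plane. The plane Dirichlet integral of $w$ over this disk is at
most $Cr^{-1}\|\nabla w\|_{L^2}^2$.
On some concentric circle with radius in $(r/4,r/2)$, the mean of $|w|$ is at
most $Cr^{-1/2}\|w\|_{L^6}$.
By the Schwarz inequality, the means of $w$ over that circle and over the
circle of radius $1/r$ differ by at most
$C(r^{-1}\log r)^{1/2}\|\nabla w\|_{L^2}$.
The latter mean differs from $w(r,z)$ by at most
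$r^{-1}\|\nabla w\|_{L^\infty}$.

2. Let $\phi$ be the polar angle on the sphere $|x|=s$, and let
$I=[\rho^{-6},\pi-\rho^{-6}]$. Since $\int_Id\phi/\sin\phi\le C\log\rho$, the
square of the oscillation of $w$ over $I$ is at most
$C\log\rho\int_{|x|=s}|\nabla w|^2d\sigma$.
Also $\min_Iw^2\le C\rho^{-2}\int_{|x|=s}w^2d\sigma$, and the two remaining
caps have diameter at most $C\rho^{-5}$. Integration in $s$ gives the claim.
\end{proof}

Let $\mathbb P$ be the Helmholtz projection on $\R^3$. The kernel of
$e^{t\Delta}\mathbb P$ is
\[
K(x,t)=G(x,t)\mathbb I+\int_t^\infty\nabla^2G(x,s)\,ds,
\]
where $G$ is the heat kernel. It satisfies the classical estimates \cite{So}
\begin{equation}
|\partial_t^j\nabla^kK(x,t)|\le C(|x|+\sqrt t)^{-3-k-2j},
\label{oseen}
\end{equation}
and $K(x,0)=\nabla^2(4\pi|x|)^{-1}$ for $x\neq0$.

Oscillation is used in the following form. Put $t_a=2\pi/|a|$.
If $\varphi$ has period $t_a$ and mean zero, then for every $n\in\mathbb N$
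\begin{equation}
\Big|\int_0^{nt_a}H(t)\varphi(t)\,dt\Big|
\le\int_0^{t_a}|\varphi(t)|\int_t^\infty|H'(s)|\,ds\,dt .
\label{osc}
\end{equation}
To see this, subtract from $H$, on each period, its value at the right
endpoint. The same proof applies when $\varphi(t)$ is a measure on $B_R$ and
$H(t)$ is a continuous function paired with it.
By \eqref{oseen}, uniformly in $\varepsilon\ge0$,
\begin{equation}
\int_t^\infty\big|\partial_s\big(e^{-\varepsilon s}\nabla^kK(x,s)\big)\big|\,ds
\le C(|x|+\sqrt t)^{-3-k}.
\label{var}
\end{equation}

We now set
\[
v=u-\overline u,\qquad V(x)=\max_t|v(O(t)x)|,\qquad
U=\big(\,\overline{|u|^2}\,\big)^{1/2}.
\]
The function $U$ is axisymmetric, $\|U\|_{L^6}\le C$ and
$|\nabla U|^2\le\overline{|\nabla u|^2}$. Lemmas \ref{regular} and \ref{log}
give
\begin{equation}
|\overline u|\le U\le C\Big(\frac{\log(2+r)}{1+r}\Big)^{1/2}.
\label{U}
\end{equation}

\begin{proposition}\label{key}
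We have
\begin{equation}
V(x)\le C\jp{x}^{-3}+C\int_{\R^3}\jp{x-y}^{-4}\,U(y)\min\{U(y),V(y)\}\,dy
\label{V}
\end{equation}
and
\begin{equation}
\|(1+r)^{1/2}V\|_{L^4(\R^3)}\le C.
\label{V4}
\end{equation}
\end{proposition}

\begin{proof}
The extended field $u$ is Lipschitz and solenoidal in $\R^3$, and
\[
\varepsilon u-\Delta u-a\mathcal Au+\nabla p=g-\dv(u\otimes u)
\qquad\text{in }\R^3,
\]
where
\[
g=f1_\Omega+T(u,p)\nu\,d\sigma
+\big(\varepsilon ax^\perp+a^2(x^\perp)^\perp\big)1_{\R^3\setminus\Omega}.
\]
By Lemma \ref{regular}, $g$ is a measure supported in $B_R$ whose total
variation is at most $C$. We claim that
\begin{equation}
\varepsilon u-\Delta u-a\mathcal Au=\mathbb P\big(g-\dv(u\otimes u)\big).
\label{projected}
\end{equation}
The difference of the two sides is a tempered distribution with zero curl and
zero divergence, so it is a polynomial. Pair it with
$\rho^{-3}\varphi(x/\rho)$, where $\varphi\in C_0^\infty$.
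Since $u\in L^6$ and $\mathcal A$ commutes with dilations, the result tends to
zero as $\rho\to\infty$. Hence the polynomial vanishes.

Put $g'=g-\overline g$ and
\[
F=u\otimes u-\overline{u\otimes u}
=\overline u\otimes v+v\otimes\overline u+v\otimes v-\overline{v\otimes v}.
\]
Subtracting from \eqref{projected} its mean, we obtain
\[
\frac d{dt}\big(e^{-\varepsilon t}S_{at}e^{t\Delta}v\big)
=-e^{-\varepsilon t}K(\cdot,t)*S_{at}(g'-\dv F).
\]
As $\|e^{t\Delta}v\|_{L^\infty}\le Ct^{-1/4}$, it follows that for
$|x|\ge2R$
\begin{equation}
v(x)=\lim_{n\to\infty}\int_0^{nt_a}e^{-\varepsilon t}
\big(K(\cdot,t)*S_{at}g'-\nabla K(\cdot,t)*S_{at}F\big)(x)\,dt .
\label{repre}
\end{equation}
Both $S_{at}g'$ and $S_{at}F$ are periodic in $t$ with mean zero.
By \eqref{osc} and \eqref{var}, the term with $g'$ is bounded by $C|x|^{-3}$,
and the term with $F$ is bounded by
\begin{equation}
C\int_{\R^3}\int_0^{t_a}(|x-y|+\sqrt t)^{-4}\,|F(O(at)y)|\,dt\,dy .
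\label{F-term}
\end{equation}
Since $u$ is bounded and $\overline{|v|^2}\le\min\{U,V\}^2$, we have
\[
\max_t|F(O(t)y)|\le CV(y),\qquad \overline{|F|}\le CU\min\{U,V\}.
\]
In \eqref{F-term} we use the first bound where $|x-y|<\lambda$ and the second
elsewhere. The resulting majorant is axisymmetric, so that
\[
V\le k_\lambda*V+C\jp{\cdot}^{-3}
+C_\lambda\jp{\cdot}^{-4}*\big(U\min\{U,V\}\big),\qquad
k_\lambda=C|x|^{-2}1_{B_\lambda}.
\]
This holds in $B_{2R}$ as well, because $V\le C$.
Fix $\lambda$ so small that
$k_\lambda*\jp{\cdot}^{-j}\le\frac12\jp{\cdot}^{-j}$ for $j=0,3,4$.
Iterating the last inequality gives \eqref{V}.

For $0\le s<1$ the function $\jp{x}^{s-4}$ is integrable. Hence \eqref{V} and
the Young inequality yield
\[
\|(1+r)^sV\|_{L^4}\le C+C\|(1+r)^sU\min\{U,V\}\|_{L^4}.
\]
By \eqref{U} we have $U\le C(1+r)^{-2/5}$. Therefore
$(1+r)^{1/5}U^2\le CU^{3/2}\in L^4$, which bounds the left side for $s=1/5$.
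Since $(1+r)^{1/2}UV\le C(1+r)^{1/5}V$, we then obtain the bound for $s=1/2$.
\end{proof}

\section{Proof of Theorem \ref{structure}}\label{proof-1}

Here and in section \ref{proof-2} we have $\varepsilon=0$, and constants may
depend on the solution.

Given $\eta>0$, we have $U\le\eta$ outside some ball. Thus \eqref{V} implies
\[
V\le C_\eta\jp{\cdot}^{-3}+C\eta\,\jp{\cdot}^{-4}*V,
\]
with $C$ independent of $\eta$.
For $\lambda>0$ the function $w_\lambda=\jp{\cdot}^{-3}+\lambda$ satisfies
$\jp{\cdot}^{-4}*w_\lambda\le Cw_\lambda$, uniformly in $\lambda$.
The finite number $\sup V/w_\lambda$ therefore satisfies
\[
\sup V/w_\lambda\le C_\eta+C\eta\sup V/w_\lambda .
\]
We fix $\eta$ small and let $\lambda\to0$ to find
\begin{equation}
|v(x)|\le C\jp{x}^{-3}.
\label{v-decay}
\end{equation}
Together with \eqref{U}, this proves \eqref{off-axis}.

It follows that $F(y)=o(|y|^{-3})$. Since
\[
\int_0^{t_a}(|x|+\sqrt t)^{-4}dt\le C|x|^{-2}\jp{x}^{-2}\in L^1(\R^3),
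\]
the region $|y|\ge|x|/2$ contributes $o(|x|^{-3})$ to \eqref{F-term}.
The region $|y|<|x|/2$ contributes $O(|x|^{-4}\log|x|)$.

In the first term of \eqref{repre} we replace $K(x-y,t)$ by $K(x,t)$.
By \eqref{osc} and \eqref{oseen}, the error is $O(|x|^{-4})$.
The horizontal part of $\int g$ equals that of $N$, which is
$-(N^\perp)^\perp$. Hence
\[
\int_{\R^3}S_{at}g'=-O(at)^T(N^\perp)^\perp
=\frac1a\,\frac d{dt}\,O(at)^TN^\perp .
\]
Integration by parts in $t$ turns the main term into
\[
-\frac1aK(x,0)N^\perp-\frac1a\int_0^\infty\partial_tK(x,t)\,O(at)^TN^\perp dt .
\]
The integral is $O(|x|^{-5})$ by \eqref{osc} and \eqref{oseen}.
The first term is the dipole in \eqref{dipole}. \hfill$\Box$

\section{Proof of Theorem \ref{decay}}\label{proof-2}

In this section $\rho$ is large, and $\delta$ denotes a positive number which
can be taken arbitrarily small and may change from line to line.
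We use two elementary remarks.

(a) If $w=O(|x|^{-\alpha})$ and all derivatives of $w$ are bounded, then
$\nabla^kw=O(|x|^{-\alpha+\delta})$ for every $k$, by interpolation on unit
balls.

(b) If $w=O(|x|^{-\alpha})$ in $E$ with $\alpha>3$, then $w=\dv H$ with
$H(x)=-x\int_1^\infty w(tx)t^2dt=O(|x|^{1-\alpha})$.

Averaging \eqref{ns}, we obtain
\begin{equation}
-\Delta\overline u+\overline u\cdot\nabla\overline u+\nabla\overline p
=-\dv\Pi\quad\text{in }E,\qquad \Pi=\overline{v\otimes v}.
\label{mean}
\end{equation}
By \eqref{v-decay} and (a), $\nabla^k\Pi=O(|x|^{-6+\delta})$ for all $k$.
Write
\[
\overline u=b+\overline u_\theta e_\theta,\qquad b=b_re_r+b_ze_3,\qquad
\curl b=\zeta x^\perp,\qquad J=\overline u_\theta/r .
\]
The fields $b$ and $\overline u_\theta e_\theta$ are the even and odd parts of
$\overline u$ under reflection in a plane containing the axis.
They are solenoidal, they inherit \eqref{leray}, and in $E$ they inherit the
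conclusions of Lemma \ref{regular}.
In particular $\zeta$ is smooth, $\nabla\zeta$ is bounded and $\zeta\to0$ at
infinity. With
\[
L_j=-\Delta+\frac jr\,\partial_r+b\cdot\nabla,
\]
the usual equations for the swirl and the azimuthal vorticity read
\begin{equation}
L_2\Gamma=-\dv(\Pi x^\perp),\qquad
L_{-2}\zeta=\dv H_0,\qquad H_0=J^2e_3+O(|x|^{-4}).
\label{scalar}
\end{equation}
Here (b) has been applied to
$r^{-1}e_\theta\cdot\curl\dv\Pi=O(|x|^{-5})$.

We need two maximum principles. The first is proved by the truncation method
of De Giorgi and Stampacchia.

\begin{lemma}\label{max}
Let $w\in C^\infty(\overline E)$ be axisymmetric and tend to zero at infinity.
Suppose that $L_jw\le\dv H$, and that either $j\le0$ or $w=0$ on the axis.
If $Q\subset E$ is open and axisymmetric, and $2\le q_1<3<q_2<\infty$, then
\[
\sup_Qw\le\sup_{\partial Q}w^++C\big(\|H\|_{L^{q_1}(Q)}+\|H\|_{L^{q_2}(Q)}\big),
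\]
where $C$ depends only on $q_1$ and $q_2$.
\end{lemma}

\begin{proof}
Fix $k_*>\sup_{\partial Q}w^+$. For $k\ge k_*$ we test with
$w_k=(w-k)^+1_Q$, which has compact support in $Q$.
The term with $b$ vanishes, and
\[
\int\frac jr\,w_k\,\partial_rw_k\,dx=-\pi j\int_{r=0}w_k^2\,dz\ge0 .
\]
Let $\mu(k)=|\{w_k>0\}|$. The Sobolev and H\"older inequalities give
\[
(k'-k)\mu(k')^{1/6}\le C\|H\|_{L^q(Q)}\,\mu(k)^{1/2-1/q}
\qquad(k'>k,\ q\ge2).
\]
For $i\in\mathbb Z$ put $k_i=\inf\{k\ge k_*;\ \mu(k)\le2^{-i}\}$. Then
\[
k_{i+1}-k_i\le C\|H\|_{L^q(Q)}\,2^{-i(1/3-1/q)}.
\]
We sum over $i$, taking $q=q_1$ for $i<0$ and $q=q_2$ for $i\ge0$.
Since $k_i=k_*$ for very negative $i$, and $k_i\to\max\{k_*,\sup_Qw\}$ as
$i\to\infty$, the lemma follows.
\end{proof}

Suppose $Q\subset\{|x|\ge\rho\}$ and $\alpha>1$. Taking $q_1,q_2$ close to
$3$, we see that the error term in Lemma \ref{max} is at most
\begin{equation}
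\begin{aligned}
&C\rho^{1-\alpha+\delta}&&\text{if }H=O(|x|^{-\alpha}),\\
&C\rho^{1/3-\alpha+\delta}&&\text{if }H=O(|x|^{-\alpha}(1+r)^{-2}).
\end{aligned}
\label{error}
\end{equation}

\begin{lemma}\label{flux}
Let $w$ be as in Lemma \ref{max}. Suppose in addition that
$\nabla w=O(|x|)$, that $\dv H\in L^1(E)$, and that $H=O(|x|^{-\alpha})$ with
$\alpha>2$. Then $w^+=O(|x|^{-1}\log|x|)$.
\end{lemma}

\begin{proof}
For $k,t>0$ we test over $E$ with $\min\{(w-k)^+,t\}$.
This function has bounded support and is at most $t$. Its primitive with
respect to $w$ lies between $0$ and $t|w|$.
So the right side and the boundary terms on $|x|=R$ are bounded by $Ct$, while
the term on the axis has the favorable sign as before.
Using the Hardy inequality and letting $k\to0$, we get
\[
\int_E\Big(|\nabla\widetilde w|^2+\frac{\widetilde w^2}{|x|^2}\Big)dx\le Ct,
\qquad\widetilde w=\min\{w^+,t\}.
\]
Choose $2t=\sup_{|x|\ge2\rho}w^+$. We may assume $t\ge1/\rho$.
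By Lemma \ref{max} and \eqref{error}, $\max_{|x|=s}\widetilde w=t$ for all
$s\in(\rho,2\rho)$. Lemma \ref{log} now gives
$\rho t^2\le Ct\log\rho+C\rho^{-7}$, and hence $t\le C\rho^{-1}\log\rho$.
\end{proof}

\noindent\emph{Proof of the pointwise decay.}
Lemma \ref{flux}, applied to $\pm\Gamma$, gives the estimate of $\Gamma$ in
\eqref{rates}. Suppose that
\begin{equation}
b=O(|x|^{-\beta})\qquad\text{for some }\beta\in[0,2/5).
\label{hyp}
\end{equation}
This is true for $\beta=0$, and we shall improve it in three steps.

\emph{Step 1: the swirl.}
Let $|z_0|=\rho$ and $\ell=c\rho^\beta$. The constant $c>0$ is chosen so small
that $\ell|b|\le1/2$ in the rectangle $0<r<\ell$, $|z-z_0|<\ell$.
There the function $\varphi=8r/\ell+(z-z_0)^2/\ell^2$ satisfies
\[
L_2\varphi=\frac8\ell\Big(\frac1r+b_r\Big)-\frac2{\ell^2}
+\frac{2b_z(z-z_0)}{\ell^2}\ge\frac1{\ell^2},
\]
while $|L_2\Gamma|\le C\rho^{-4}$.
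On the side $r=0$ we have $\Gamma=0$, and on the other three sides
$\varphi\ge1$. By comparison, $|\Gamma|\le C\rho^{-1}(\log\rho)\varphi$ in the
rectangle. Setting $z=z_0$ gives
$|\overline u_\theta|\le C\rho^{-1-\beta}\log\rho$ for $r<\ell$.
Farther from the axis we simply use $\overline u_\theta=\Gamma/r$.
Since $|J|\le|\nabla(\overline u_\theta e_\theta)|$, remark (a) yields
\begin{equation}
\nabla^k(\overline u_\theta e_\theta)=O(|x|^{-1-\beta+\delta}),\qquad
J=O\big(|x|^{-1-\beta+\delta}(1+r)^{-1}\big).
\label{swirl}
\end{equation}

\emph{Step 2: the vorticity.}
Put $M(\rho)=\sup_{|x|\ge\rho}|\zeta|$ and $A'_\rho=\{\rho/2<|x|<4\rho\}$.
By Lemma \ref{max}, \eqref{error} and \eqref{swirl},
\begin{equation}
M(2\rho)\le\max_{|x|=s}|\zeta|+C\rho^{-5/3-2\beta+\delta}
\qquad(\rho<s<2\rho).
\label{mono}
\end{equation}
Let $\varphi\in C_0^\infty(E)$ be nonnegative and axisymmetric.
Testing the equation for $\zeta$ with $\varphi\zeta$ and dropping the term on
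the axis, we find
\begin{equation}
\int\varphi|\nabla\zeta|^2dx\le
\int\zeta^2\Big(\frac{\Delta\varphi+b\cdot\nabla\varphi}2
-\frac{\partial_r\varphi}r\Big)dx-\int H_0\cdot\nabla(\varphi\zeta)\,dx .
\label{cacc}
\end{equation}
Let $\chi$ be a standard radial cut-off function, equal to $1$ on $A_\rho$ and
supported in $A'_\rho$. The choice $\varphi=\chi^2$ gives
\begin{equation}
\int_{A_\rho}|\nabla\zeta|^2dx\le
C\int_{A'_\rho}\Big(\frac1{\rho^2}+\frac{|b|}\rho\Big)\zeta^2dx
+C\rho^{-3-4\beta+\delta}.
\label{cacc1}
\end{equation}
We claim that
\begin{equation}
\int_{\rho/2}^{4\rho}\max_{|x|=s}|b|^2ds
+\int_{\rho/2}^{4\rho}\Big(\int_{|x|=s}|\zeta|\,d\sigma\Big)^2ds\le C\log\rho .
\label{slices}
\end{equation}
For the first integral this follows from Lemma \ref{log}.
For the second, split each sphere at $r=1/\rho$.
The two caps contribute $O(\rho^{-2})$ to the inner integral.
On the rest of the sphere $\int r^{-2}d\sigma\le C\log\rho$, so we can apply
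the Schwarz inequality and use $r\zeta\in L^2$.

From \eqref{slices} we obtain
\begin{equation}
\int_{A'_\rho}|\zeta|\,dx\le C(\rho\log\rho)^{1/2},\qquad
\int_{A'_\rho}|b||\zeta|\,dx\le C\log\rho .
\label{L1}
\end{equation}
The integral on the right of \eqref{cacc1} is therefore at most
$CM(\rho/2)\rho^{-1}\log\rho$.
We square \eqref{mono}, average in $s$ and apply Lemma \ref{log}. This gives
\[
M(2\rho)^2\le CM(\rho/2)\,\vartheta(\rho)+C\vartheta(\rho)^2,\qquad
\vartheta(\rho)=\frac{(\log\rho)^2}{\rho^2}+\rho^{-5/3-2\beta+\delta}.
\]
Along the sequence $\rho=4^i$, the quotients $y_i=M/\vartheta$ satisfy
$y_{i+1}^2\le C(y_i+1)$, so they are bounded. Thus
\begin{equation}
\zeta=O(\vartheta(|x|)).
\label{zeta}
\end{equation}

\emph{Step 3: the velocity.}
Let $\ell=\vartheta(|x|)^{-2/5}$, which is $o(|x|)$.
The interior estimate for $-\Delta b=\curl\curl b$ gives
\[
|b(x)|\le C\ell\sup_{|y-x|<\ell}|\curl b(y)|+C\ell^{-1/2}\|b\|_{L^6}.
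\]
If $r\le\ell$, the right side is at most
$C\ell^2\vartheta(|x|)+C\ell^{-1/2}$. If $r>\ell$, we use \eqref{off-axis}.
In both cases
\begin{equation}
|b(x)|\le C\vartheta(|x|)^{1/5}(\log|x|)^{1/2}.
\label{b}
\end{equation}

For $\beta=0$ this gives $b=O(|x|^{-1/3+\delta})$.
So we may repeat the argument with $\beta=1/4$, and then
$\vartheta(\rho)\le C\rho^{-2}(\log\rho)^2$.
By \eqref{b}, hypothesis \eqref{hyp} now holds for every $\beta<2/5$, and so
does \eqref{swirl}.
The first two estimates in \eqref{rates} follow from \eqref{b}, \eqref{zeta},
\eqref{swirl}, \eqref{v-decay} and (a). \hfill$\Box$
\bigskip

We turn to summability. By \eqref{projected},
$\nabla p=(\mathbb I-\mathbb P)(g-\dv(u\otimes u))$.
By the Calder\'on--Zygmund estimate we may add a constant so that
$p\in L^3(E)$. Since $\nabla\overline p$ is bounded by \eqref{mean}, we have
$\overline p\to0$ at infinity. The meridional part of \eqref{mean} is
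\begin{equation}
-\Delta b+b\cdot\nabla b+\nabla\overline p=h,
\label{merid}
\end{equation}
where $h$ is $r^{-1}\overline u_\theta^2e_r$ minus the meridional part of
$\dv\Pi$. From \eqref{swirl} and
$\dv(r^{-1}\overline u_\theta^2e_r)=2J\partial_r\overline u_\theta$ we get
\begin{equation}
|h|+|\dv h|\le C|x|^{-14/5+\delta}(1+r)^{-1},\qquad
b\cdot h=O(|x|^{-16/5+\delta}).
\label{h}
\end{equation}
The total head pressure $\Phi=\overline p+|b|^2/2$ belongs to $L^3(E)$, tends
to zero at infinity and satisfies
\begin{equation}
\nabla\Phi=b\times\curl b+Y,\qquad
Y=h-\nabla\zeta\times x^\perp-2\zeta e_3,
\label{lamb}
\end{equation}
as well as $L_0\Phi=-|\curl b|^2-\dv h+b\cdot h$.
By \eqref{h} and (b), we have
\begin{equation}
L_0\Phi\le\dv H,\qquad H=O(|x|^{-13/6}),\qquad\dv H\in L^1(E).
\label{sub}
\end{equation}
Lemma \ref{flux} therefore gives
\begin{equation}
\Phi^+=O(|x|^{-1}\log|x|).
\label{Phi-point}
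\end{equation}
The main point is that, in the mean, this bound can be improved by a power.

\begin{proposition}\label{head}
We have $\displaystyle\int_{A_\rho}\Phi^+dx\le C\rho^{2-1/50}$.
\end{proposition}

\begin{proof}
\emph{Step 1: two integral estimates.}
By \eqref{L1} and \eqref{zeta},
$\int_{A'_\rho}\zeta^2dx\le C\rho^{-3/2+\delta}$.
Since $r\zeta\in L^2$, the H\"older inequality gives
$\int_{A'_\rho}r^{1/2}\zeta^2dx\le C\rho^{-9/8+\delta}$.
Take $\varphi=r^2\chi^2$ in \eqref{cacc}. Then
$|\Delta\varphi|+|\nabla\varphi|/r\le C$, and
$|b\cdot\nabla\varphi|\le Cr^{1/2}\rho^\delta$ by \eqref{off-axis}.
Moreover $\int_{A'_\rho}r^2|H_0|^2dx\le C\rho^{-2}$.
Hence $\int_{A_\rho}r^2|\nabla\zeta|^2dx\le C\rho^{-9/8+\delta}$, and so
\begin{equation}
\|Y\|_{L^2(A_\rho)}\le C\rho^{-9/16+\delta}.
\label{Y}
\end{equation}

Let $\psi(r,z)=\int_0^rb_z(s,z)\,s\,ds$ be the stream function. It satisfies
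\[
rb_r=-\partial_z\psi,\qquad rb_z=\partial_r\psi,\qquad
-\dv(r^{-2}\nabla\psi)=\zeta\quad(r>0).
\]
For $\lambda>0$ we multiply the last equation by $\chi$ times the truncation
of $\psi$ at $\pm2\lambda$. No term arises on the axis, because
$\psi=O(r^2)$. Using \eqref{L1} and \eqref{off-axis}, we obtain
\begin{equation}
\int_{A_\rho\cap\{|\psi|<2\lambda\}}|b|^2dx
\le C\lambda\int_{A'_\rho}\Big(|\zeta|+\frac{|b|}{r\rho}\Big)dx
\le C\lambda\rho^{1/2+\delta}.
\label{strip}
\end{equation}

\emph{Step 2: choice of streamlines.}
Let $\lambda$ be large. By \eqref{off-axis}, the set $\{|\psi|\ge\lambda\}$
lies in $\{r\ge r_\lambda\}$, where $r_\lambda=\lambda^{2/3-\delta}$.
Let $\Theta(c)$ be the total variation of $\Phi$ along the level set
$\{|\psi|=c\}$ in the meridian half-plane.
By \eqref{lamb} we have $b\cdot\nabla\Phi=b\cdot Y$.
We apply the coarea formula, and then \eqref{Y} and \eqref{strip} on dyadic
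shells. This gives
\[
\frac1\lambda\int_\lambda^{2\lambda}\Theta(c)\,dc
=\frac1{2\pi\lambda}\int_{\lambda<|\psi|<2\lambda}|b\cdot Y|\,dx
\le C\lambda^{-1/2}r_\lambda^{-5/16+\delta}.
\]
By the Sard theorem there is $c\in(\lambda,2\lambda)$ such that $\pm c$ are
regular values of $\psi$ and
\begin{equation}
\Theta(c)\le C\lambda^{-17/24+\delta}.
\label{theta}
\end{equation}

The set $\{|\psi|=c\}$ is a locally finite union of disjoint smooth curves
$\gamma$. Each of them is closed, or goes to infinity at both ends.
Let $Q_\gamma$ be the side of $\gamma$ which does not contain the strip
$\{r<r_\lambda\}$. Any two of these sets are nested or have disjoint closures.
A segment joining a point to the axis meets only finitely many curves, so each
$Q_\gamma$ is contained in a maximal one.
If a point lies in no $\overline{Q_\gamma}$, then a generic path from it to
the axis crosses every curve an even number of times. Hence $|\psi|<c$ at
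that point.
Finally, Lemma \ref{max}, \eqref{error} and \eqref{sub} show that
\begin{equation}
\sup_{Q_\gamma}\Phi^+\le\sup_\gamma\Phi^++Cr_\lambda^{-7/6+\delta}
\le\sup_\gamma\Phi^++C\lambda^{-17/24}.
\label{inside}
\end{equation}

\emph{Step 3: integration along rays.}
We claim that for every $x\in E$
\begin{equation}
\Phi^+(x)\le\int_{|x|}^\infty
\big(|\nabla\Phi|\,1_{\{|\psi|<2\lambda\}}\big)\Big(\frac{sx}{|x|}\Big)ds
+\Theta(c)+C\lambda^{-17/24}.
\label{ray}
\end{equation}
Follow the ray from $x$ to infinity. Suppose we reach the closure of a maximal
$Q_\gamma$. If $\gamma$ is unbounded, we stop; since $\Phi\to0$ along
$\gamma$, we have $\sup_\gamma\Phi^+\le\osc_\gamma\Phi$.
If $\gamma$ is closed, we jump to the last point of the ray on $\gamma$.
Such a jump, started on $\gamma$, changes $\Phi^+$ by at most
$\osc_\gamma\Phi$.
Only the starting point $x$ can lie inside $Q_\gamma$, and in that case we
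first use \eqref{inside}.
Each curve is used at most once, and $|\psi|<c$ between the jumps.
If we never stop, we go to infinity, where $\Phi\to0$.
Since $\sum_\gamma\osc_\gamma\Phi\le\Theta(c)$, this proves \eqref{ray}.

We average \eqref{ray} over $A_\rho$, and use \eqref{lamb} and
\eqref{Y}--\eqref{theta} together with $\curl b\in L^2$:
\begin{align*}
\rho^{-3}\int_{A_\rho}\Phi^+dx
&\le C\int_{|y|\ge\rho,\ |\psi|<2\lambda}\frac{|b||\curl b|+|Y|}{|y|^2}\,dy
+C\lambda^{-17/24+\delta}\\
&\le C\lambda^{1/2}\rho^{-7/4+\delta}+C\rho^{-17/16+\delta}
+C\lambda^{-17/24+\delta}.
\end{align*}
Take $\lambda=\rho^{13/9}$. Up to $\delta$, the three exponents of $\rho$ are
$-37/36$, $-17/16$ and $-221/216$. All of them are less than $-1-1/50$.
\end{proof}

\noindent\emph{Proof of the summability.}
Let $x_0=(0,0,z_0)$, $s=|x-x_0|$ and $n=(x-x_0)/s$.
For a positive weight $\kappa(s)$ put
\[
m=-s\kappa'/\kappa,\qquad X=-\kappa(s)\,re_r .
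\]
Then $\dv X=-\kappa(2-mr^2/s^2)$ and
$b\cdot(b\cdot\nabla X)=\kappa\{-b_r^2+m(r/s)b_r(b\cdot n)\}$.
Substituting $\overline p=\Phi-|b|^2/2$, we arrive at the identity
\begin{equation}
b\cdot(b\cdot\nabla X)+\overline p\,\dv X
=\kappa\Big\{\frac m2(b\cdot n)^2+\Big(1-\frac m2\Big)b_z^2
-\Big(2-\frac{mr^2}{s^2}\Big)\Phi\Big\}.
\label{virial}
\end{equation}
Suppose that $0\le m\le2$. We test \eqref{merid} with $\chi X$, where
$0\le\chi\in C_0^\infty(E)$. By \eqref{virial},
\begin{equation}
\begin{split}
&\int\chi\kappa\Big\{\frac m2(b\cdot n)^2
+\Big(1-\frac m2\Big)\big(b_z^2+2\Phi^-\big)\Big\}dx\\
&\quad\le2\int\chi\kappa\,\Phi^+dx
+C\int|\nabla\chi||X|\big(|b|^2+|\Phi|\big)dx
+\int\big(|b||\Delta(\chi X)|+\chi|h||X|\big)dx ,
\end{split}
\label{mora}
\end{equation}
where $\Phi^-=\max\{-\Phi,0\}$. Note also that
\begin{equation}
(r/s)^2|b|^2\le3\{(b\cdot n)^2+b_z^2\}.
\label{coer}
\end{equation}
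We use \eqref{mora} twice.

\emph{Step 1: a weight centered at the origin.}
Take $x_0=0$ and
\[
\kappa=s^{-2+1/60}(1+s/L)^{-1/60},\qquad\text{so that}\qquad
m=2-\frac1{60(1+s/L)}.
\]
Let $\chi$ vanish near $|x|=R$ and be equal to $1$ for $2R\le|x|\le\rho$, with
a standard cut-off on $A_\rho$.
For fixed $L$ the terms coming from the outer cut-off tend to zero as
$\rho\to\infty$, because $|X|\le C_L/s$ and $|b|^2,\Phi\in L^3(E)$.
The rest of the right side of \eqref{mora} is bounded uniformly in $L$, by
Proposition \ref{head}, \eqref{b} and \eqref{h}.
Letting $L\to\infty$ and using \eqref{coer}, we obtain
\[
\int_{A_\rho}\Big(\frac{r^2}{\rho^2}|b|^2+|\Phi|\Big)dx\le C\rho^{2-1/60}.
\]
To estimate $b$, we use this where $r\ge\rho^{1-1/180}$ and \eqref{off-axis}
elsewhere. With $\tau=1/600$, we conclude that
\begin{equation}
\int_{E\cap B_\rho}\big(|b|^2+|\Phi|\big)dx\le C\rho^{2-3\tau}.
\label{gain}
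\end{equation}

\emph{Step 2: weights centered on the axis.}
Cover $A_\rho\cap\{r\ge\rho^{3/4}\}$ by those of the disjoint rings
\[
\mathcal T=\{\ell\le r<2\ell,\ -\ell\le z-z_0<\ell\},\qquad
\ell=2^i\rho^{3/4}\ (i\ge0),\quad z_0\in2\ell\mathbb Z,
\]
which meet it. Put $E_{\mathcal T}=\ell^{-2}\int_{\mathcal T}|b|^2dx$.
We claim that
\begin{equation}
E_{\mathcal T}\le C\rho^{-\tau}\log\rho .
\label{ring}
\end{equation}
Let $L=\rho^{1-\tau}$. For $\ell>L$ the claim follows from \eqref{gain}.
If $\ell\le L$, then $|z_0|$ is comparable to $\rho$.
We take $\kappa=(\ell^2+s^2)^{-1}$ in \eqref{mora}, with a cut-off function
equal to $1$ for $s\le4L$ and to $0$ for $s\ge8L$.
Here $m=2s^2/(\ell^2+s^2)$, and on $\mathcal T$ we have $1\le m\le5/3$ and
$r^2/s^2\ge1/2$. Also $|X|\le C(\ell+s)^{-1}$ and
$|\Delta(\chi X)|\le C(\ell+s)^{-3}$.
By \eqref{coer}, \eqref{Phi-point}, \eqref{gain} and \eqref{h},
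\[
E_{\mathcal T}\le CL\rho^{-1}\log\rho+CL^{-2}\rho^{2-3\tau}
+C\ell^{-1/2}\|b\|_{L^6}+CL^2\rho^{-14/5+\delta}.
\]
This proves \eqref{ring}.

\emph{Step 3: conclusion.}
The part of any sphere $|x|=s$ on which $r<\ell$ has area at most $C\ell^2$.
Hence \eqref{slices} implies
\begin{equation}
\int_{B_\rho\cap\{r<\ell\}}|b|^2dx\le C\ell^2\rho^\delta .
\label{tube}
\end{equation}
Only $O(\log\rho)$ values of $\ell$ occur, so
$\sum_{\mathcal T}E_{\mathcal T}\le C\rho^\delta$.
The two-dimensional Gagliardo--Nirenberg inequality on the cross-section of
$\mathcal T$ gives
\[
\int_{\mathcal T}|b|^6dx\le
CE_{\mathcal T}\Big(E_{\mathcal T}+\int_{\mathcal T}|\nabla b|^2dx\Big)^2 .
\]
By \eqref{ring}, the sum over all rings is at most $C\rho^{-\tau+\delta}$.
By \eqref{b} and \eqref{tube}, the integral of $|b|^6$ over
$A_\rho\cap\{r<\rho^{3/4}\}$ is at most $C\rho^{-8/5+3/2+\delta}$.
Therefore $\int_{A_\rho}|b|^6dx\le C\rho^{-\tau/2}$, and for $q<6$
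\[
\int_{A_\rho}|b|^qdx\le C\rho^{3-q/2-\tau q/12}.
\]
This is summable over dyadic $\rho$ when $q>36/(6+\tau)$.
Since $u-b=O(|x|^{-4/3})$ by \eqref{swirl} and \eqref{v-decay}, any
$q_0\in(36/(6+\tau),6)$ has the required property. \hfill$\Box$

\section{Proof of Theorem \ref{existence}}\label{proof-3}

Since $ax^\perp=\curl(-a|x|^2e_3/2)$, the Hopf construction provides a smooth
solenoidal field $w$ with bounded support such that $w=ax^\perp$ on
$\partial\Omega$ and
\[
\Big|\int_\Omega(\varphi\cdot\nabla w)\cdot\varphi\,dx\Big|
\le\frac12\|\nabla\varphi\|_{L^2}^2
\]
for all solenoidal $\varphi\in H^1_0(\Omega)$, see
\cite[Chapters X and XI]{Ga-b}.
Let $0<\varepsilon\le1$. Consider \eqref{damped} in $\Omega\cap B_\rho$, with
$u=0$ on $\partial B_\rho$.
The operator $\mathcal A$ is skew-symmetric on $H^1_0(\Omega\cap B_\rho)$.
Testing with $u-w$ therefore bounds $\|\nabla u\|_{L^2}+\|u\|_{L^6}$ by a
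constant $\Lambda$ independent of $\varepsilon$ and $\rho$.
The Leray--Schauder theorem gives a smooth solution. Testing with $u$ shows
that it satisfies \eqref{energy} on $\Omega\cap B_\rho$.
We let $\rho\to\infty$ along a subsequence. The convergence is smooth on
bounded subsets of $\overline\Omega$.
We obtain a solution $u_\varepsilon$ of \eqref{damped} in $\Omega$, with the
same bound $\Lambda$, which satisfies \eqref{energy}.

Define $\Gamma_\varepsilon$, $b_\varepsilon$ and $\Pi_\varepsilon$ from
$u_\varepsilon$ as before. Then
\[
\varepsilon\Gamma_\varepsilon-\Delta\Gamma_\varepsilon
+\frac2r\,\partial_r\Gamma_\varepsilon+b_\varepsilon\cdot\nabla\Gamma_\varepsilon
=-\dv(\Pi_\varepsilon x^\perp)\qquad\text{in }E .
\]
The decisive fact is that, by \eqref{V4},
\[
\|\Pi_\varepsilon x^\perp\|_{L^2}\le C
\]
uniformly in $\varepsilon$.
Let $\varphi=\chi^2e^{-\lambda|x|}$ with $0<\lambda\le1$, where $\chi$ is
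radial, vanishes near $|x|=R$ and equals $1$ for $|x|\ge2R$.
By Lemma \ref{regular}, $\Gamma_\varepsilon$ and its derivatives grow at most
linearly. So we may test with $\varphi\Gamma_\varepsilon$.
Since $\Gamma_\varepsilon=0$ on the axis, we get
\[
\int\varphi\big(\varepsilon\Gamma_\varepsilon^2+|\nabla\Gamma_\varepsilon|^2\big)dx
=\int\Gamma_\varepsilon^2\Big(\frac{\Delta\varphi+b_\varepsilon\cdot\nabla\varphi}2
+\frac{\partial_r\varphi}r\Big)dx
+\int\Pi_\varepsilon x^\perp\cdot\nabla(\varphi\Gamma_\varepsilon)\,dx .
\]
By Lemma \ref{regular} again, the right side is at most
\[
C+C\lambda\int\varphi\,\Gamma_\varepsilon^2dx
+\frac12\int\varphi|\nabla\Gamma_\varepsilon|^2dx,
\]
with $C$ independent of $\varepsilon$ and $\lambda$.
For fixed $\varepsilon$ the middle term is absorbed when $\lambda$ is small.
Letting $\lambda\to0$, we see that $\Gamma_\varepsilon\in H^1(\{|x|>2R\})$,
and that its Dirichlet integral there is bounded uniformly in $\varepsilon$.
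The Sobolev inequality gives $\|\Gamma_\varepsilon\|_{L^6(E)}\le C$.

Now let $\varepsilon\to0$ along a subsequence. By Lemma \ref{regular},
$u_\varepsilon$ and the normalized pressures converge smoothly on bounded
subsets of $\overline\Omega$. The limit is a Leray solution which satisfies
\eqref{energy} and has $\Gamma\in L^6(E)$.

It remains to check \eqref{no-swirl}. Where $r\le2$ we have
$|\Gamma|\le2|\overline u|\to0$.
On unit balls centered at points with $r>2$, the first equation of
\eqref{scalar} has uniformly bounded coefficients. Its right side tends to
zero at infinity, by \eqref{v-decay} and Lemma \ref{regular}.
The local maximum estimate and $\Gamma\in L^6(E)$ then give $\Gamma\to0$ there
as well. Thus \eqref{no-swirl} holds, and Theorems \ref{structure} and
\ref{decay} apply. \hfill$\Box$

\end{document}
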